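\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\inte}{\operatorname{int}}

\title[Positive braids and dynamically convex Reeb flows]
{Positive braids and the knot types of dynamically convex Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the knots formed by periodic orbits of dynamically convex Reeb flows on
the three-sphere. We first show that a braid is conjugate to a positive braid if
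and only if it is realized by a diffeomorphism of the disk whose periodic points
all have nonnegative rotation number. It follows that, in a dynamically convex
flow, a link of periodic orbits in the complement of a Hopf orbit is the closure
of a positive braid times one negative full twist.

We then use embedded contact homology to show that an orbit of genus $g\ge1$
links some Hopf orbit at most $2g$ times. Together these results imply that, over
all dynamically convex contact forms, only finitely many knot types of each genus
occur as periodic orbits, and that such a knot has crossing number less than
$8g^2$. No nondegeneracy is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the problem of deciding which knots can be closed
characteristics of convex hypersurfaces in $\R^4$ or, more generally, periodic
orbits of dynamically convex Reeb flows on $S^3$. Without a convexity assumption
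there is no restriction: Etnyre and Ghrist \cite{EG} found a single Reeb flow on
$S^3$ whose orbits realize all knot types. Dynamical convexity was introduced by
Hofer, Wysocki and Zehnder \cite{HWZ}, who proved that it holds on strictly convex
hypersurfaces and that it forces some orbit to bound a disk-like global surface of
section. Further restrictions were found by Hryniewicz \cite{Hr} and by
Hryniewicz, Salom\~ao and Siefring \cite{HSS}. Recently Hryniewicz and Salom\~ao
\cite{HS} proved that every periodic orbit $K$ of such a flow is a fibered knot
whose self-linking number and genus satisfy
\begin{equation}\label{e:sl}
\slk(K)=2g(K)-1 .
\end{equation}

These conditions leave infinitely many candidates in every genus $g\ge2$, by a
construction of Misev \cite{Mi}. The situation is different for systems whose
orbits are closed positive braids, such as the Lorenz flow \cite{BW} and monotone
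twist maps \cite{GVV}, because there are only finitely many positive braid knots
of a given genus. Two difficulties prevent a direct comparison with these systems.
First, the return map to a disk-like section need not be a twist map, and two of
its orbits may turn around each other in the negative direction. Second, dynamical
convexity is a condition on periodic orbits alone, and does not come with an
estimate along the other trajectories.

Our goal is to show that the finiteness statement nevertheless holds for
dynamically convex flows. We prove that one full twist compensates for all of the
negative turning, so that the braid formed by an orbit about the boundary of a
disk-like section becomes positive, up to conjugacy, once a full twist is added.
This is deduced from a dynamical characterization of positive braids which applies
to all diffeomorphisms of the disk. Since the length of the full twist grows with
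the number of strands, the genus still does not bound the length of the braid. We
therefore show that the section can be chosen so that the number of strands is at
most twice the genus.

Several of the ingredients have precedents. The rotation of tangent vectors has
been compared with the linking of pairs of orbits by B\'eguin and Boubaker
\cite{BB} and by Florio \cite{Fl}. That positivity of a braid can be read from
winding numbers of arcs is due to Wiest \cite{Wi}, and in a categorical form to
Brav and Thomas \cite{BT}. We use a smooth version of this fact, proved with
Smale's deformation of vector fields \cite{Sm}. Unknotted orbits are detected in
degree two of embedded contact homology by Hryniewicz, Hutchings and Ramos
\cite{HHR}. Our bound on the number of strands combines an index count of that
kind with the work of Colin, Ghiggini and Honda \cite{CGH1,CGH2}.

\section{Background and main results}

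\subsection{Disk isotopies and braids}

All angles are measured in full turns. Let $D\subset\R^2$ be the closed unit disk.
A \emph{disk isotopy} is a smooth path $f=(f_t)_{t\in[0,1]}$ of diffeomorphisms of
$D$ with $f_0=\operatorname{id}$. We also write $f$ for the map $f_1$, and $f^k$
for the $k$-fold concatenation. The group $\Diff^+(D)$ retracts onto the rotations
\cite{Sm}. Hence two isotopies with the same end point differ, up to homotopy, by
a number of full rotations.

For $x\ne y$ in $D$ let $w_f(x,y)\in\R$ be the variation of the argument of
$f_t(y)-f_t(x)$. For a nonzero tangent vector $v$ at $x$ let $w_f(x;v)$ be the
variation of the argument of $Df_t(x)v$. These \emph{winding numbers} depend only
on the homotopy class of the isotopy, and they add under concatenation. The
\emph{rotation number} of a fixed point $x$ is
\[
\rot_f(x)=\lim_{k\to\infty}\tfrac1k\,w_{f^k}(x;v).
\]
We will use the following elementary properties.
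\begin{enumerate}
\item[(W1)] If $x_k\neq y_k$ both tend to $x$ and the direction of $y_k-x_k$ tends
to that of $v$, then $w_f(x_k,y_k)\to w_f(x;v)$.
\item[(W2)] We have $w_f(x;-v)=w_f(x;v)$ and $|w_f(x;v)-w_f(x;v')|<\frac12$ for
all $v,v'$.
\item[(W3)] If $f(x)=x$ and $v$ is an eigenvector of $Df(x)$, then
$w_f(x;v)=\rot_f(x)$.
\end{enumerate}
We say that $f$ has \emph{nonnegative rotation} if $\rot_{f^k}(x)\ge0$ whenever
$k\ge1$ and $f^k(x)=x$. Points of $\partial D$ are included in this condition.

A finite set $X\subset\inte D$ with $f(X)=X$ traces out a braid $\beta(f,X)$. It
is well defined up to conjugacy, and it is a definite element of the braid group
$B_n$ when $X$ lies on the horizontal diameter. The generator $\sigma_i$ exchanges
two adjacent points counterclockwise. A braid is \emph{positive} if it is a
possibly empty product of the $\sigma_i$. The full twist $\Delta^2$ is central,
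and is a positive word of length $n(n-1)$. Adding a full rotation to $f$
multiplies $\beta(f,X)$ by $\Delta^2$ and adds $1$ to all winding numbers of $f$.

\subsection{Dynamically convex Reeb flows}

Let $\lambda$ be a contact form on $S^3$, with Reeb vector field $R$ and contact
structure $\xi$. We orient $S^3$ by $\lambda\wedge d\lambda$ and fix a global
symplectic frame $\tau$ of $\xi$. For a periodic orbit $\gamma$, let
$\rho(\gamma)$ be the rotation number of the linearized flow along $\gamma$ in
this frame. If $\gamma$ is nondegenerate, its Conley--Zehnder index is
\[
\CZ(\gamma)=\lfloor\rho(\gamma)\rfloor+\lceil\rho(\gamma)\rceil .
\]
The form $\lambda$ is \emph{dynamically convex} if every periodic orbit has index
at least $3$, where the index is extended lower semicontinuously to degenerate
orbits. Equivalently, $\rho(\gamma)>1$ for every periodic orbit.

The self-linking number $\slk(\gamma)$ of a simple orbit is its linking number with
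a push-off along $\tau$. The rotation number of $\gamma$ in the Seifert framing is
then $\slk(\gamma)+\rho(\gamma)$. A \emph{Hopf orbit} is an unknotted simple orbit
with $\slk=-1$.

For a simple orbit $K$, let $M_K$ be the real blow-up of $S^3$ along $K$. The Reeb
flow extends smoothly to $M_K$, and on the boundary torus it is the action of the
linearized flow on normal rays. We will use the following result.

\begin{theorem}[Hryniewicz--Salom\~ao {\cite[Theorems 1.2 and 1.3]{HS}}]
\label{t:HS}
Let $\lambda$ be dynamically convex. Any two distinct simple periodic orbits link
positively. Every simple periodic orbit $K$ satisfies \eqref{e:sl}, and binds an
open book whose pages are $\partial$-strong global surfaces of section.
\end{theorem}

The last assertion says that a page is a global section of the extended flow on
$M_K$, boundary included. Thus there is a smooth fibration $\Pi:M_K\to\R/\Z$ in
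the cohomology class $\lk(\cdot,K)$ with $d\Pi(R)>0$ on all of $M_K$.

\subsection{Main results}\label{ss:main}

Our main theorem is the following.

\begin{theorem}\label{t:main}
Let $K$ be a simple periodic orbit of genus $g\ge1$ of a dynamically convex
contact form on $S^3$. Then $K$ is the closure of a braid $\Delta^{-2}p\in B_n$,
where $n\le2g$ and $p$ is a positive word of length $n^2+2g-1$.

In particular, only finitely many knot types of each genus occur as periodic
orbits of dynamically convex contact forms on $S^3$.
\end{theorem}

The finite list of candidates depends only on $g$. We do not determine which of
the candidates occur, and we do not claim that the bound $2g$ is optimal for
$g\ge2$.

\begin{corollary}\label{c:invariants}
A knot $K$ as in Theorem \ref{t:main} has braid index at most $2g$, crossing
number at most $8g^2-1$, and maximal Thurston--Bennequin number $2g-1$.
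\end{corollary}

For every $g\ge2$, Misev \cite{Mi} constructs infinitely many strongly
quasipositive fibered knots with the Seifert form of the torus knot $T(2,2g+1)$.
Each has a transverse representative satisfying \eqref{e:sl}. By Theorem
\ref{t:main}, all but finitely many of them are not orbits of any dynamically
convex flow.

Theorem \ref{t:main} combines two separate statements about Reeb flows. The first
applies to every disk-like section, and to links as well as knots.

\begin{theorem}\label{t:closure}
Let $P$ be a Hopf orbit of a dynamically convex contact form on $S^3$, and let $L$
be a finite union of periodic orbits different from $P$. Then the braid formed by
$L$ about the axis $P$ is conjugate to $\Delta^{-2}p$ for a positive braid $p$.
\end{theorem}

The factor $\Delta^{-2}$ cannot be replaced by $\Delta^{-1}$; see Appendix
\ref{a:example}. The second statement provides a good axis.

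\begin{theorem}\label{t:axis}
Let $K$ be a simple periodic orbit of genus $g\ge1$ of a dynamically convex
contact form on $S^3$. Then there is a Hopf orbit $P$ with $\lk(P,K)\le2g$.
\end{theorem}

Theorem \ref{t:closure} rests on a result which involves no contact geometry and
no invariant area form.

\begin{theorem}\label{t:braid}
A braid is conjugate to a positive braid if and only if it is conjugate to
$\beta(f,X)$ for some disk isotopy $f$ with nonnegative rotation and some finite
invariant set $X$.
\end{theorem}

That positive braids can be realized in this way is a standard fact about twist
maps. The content of the theorem is the converse.

\subsection{Overview}

Section \ref{s:winding} contains two general facts about winding numbers.
Nonnegative rotation forces any two periodic points to wind nonnegatively, and a
lower bound for the winding of \emph{all} tangent vectors forces positivity of
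braids. The first conclusion does not directly give the second hypothesis. In
Section \ref{s:braids} we connect them by passing to the Nielsen--Thurston
representative of the braid, where the winding of all tangent vectors is governed
by periodic orbits. This proves Theorem \ref{t:braid}.

Section \ref{s:reeb} contains the applications to Reeb flows. Appendix
\ref{a:collar} proves a lemma on straightening a diffeomorphism near the boundary,
and Appendix \ref{a:example} gives the example mentioned above.

\section{Winding numbers of disk isotopies}\label{s:winding}

\subsection{Pairs of fixed points}

\begin{lemma}\label{l:pairs}
Let $f$ be a disk isotopy with $\rot_f(z)\ge0$ for every fixed point $z\in D$.
Then $w_f(x,y)\ge0$ for any two distinct fixed points $x,y\in\inte D$.
\end{lemma}

\begin{proof}
Suppose that the integer $w_f(x,y)$ is negative. After adding full rotations to
$f$ we may assume that
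\begin{equation}\label{e:rot1}
w_f(x,y)=0\qquad\text{and}\qquad\rot_f(z)\ge1\ \text{ for every fixed point }z.
\end{equation}
Call a finite set $Z$ of interior fixed points \emph{unlinked} if $\beta(f,Z)$ is
trivial. The set $\{x,y\}$ is unlinked. We claim that every unlinked set $Z$ with
$|Z|\ge2$ is contained in a larger one.

Since $\beta(f,Z)$ is trivial, the isotopy is homotopic to one which fixes $Z$ at
all times. The latter lifts to an isotopy of the compact surface $D_Z$ obtained by
blowing up the points of $Z$. The fixed points of the lifted map whose
trajectories are contractible in $D_Z$ form a Nielsen class. By homotopy
invariance \cite{Ji}, its index is
\[
\chi(D_Z)=1-|Z|\neq0 .
\]
So the class contains a point $q$, and the trajectory of $q$ has winding number
zero about every $z\in Z$.

If $q$ lies on the circle over some $z\in Z$, it is the direction of an
eigenvector $v$ of $Df(z)$ with $w_f(z;v)=0$. This contradicts (W3) and
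\eqref{e:rot1}. If $q\in\partial D$, its trajectory stays in $\partial D$ and has
degree zero. The vector tangent to $\partial D$ at $q$ is then an eigenvector with
winding number zero, which gives the same contradiction. Thus $q$ is an interior
fixed point outside $Z$. Its trajectory is contractible in $D\setminus Z$, so
$Z\cup\{q\}$ is unlinked. This proves the claim.

We obtain an infinite sequence of distinct fixed points $z_k$ with
$w_f(z_j,z_k)=0$ for all $j\ne k$. Pass to a subsequence converging to a fixed
point $z$, and let $v$ be a limit direction of the vectors $z_{k+1}-z_k$. Then
$Df(z)v=v$, and $w_f(z;v)=0$ by (W1). Hence $\rot_f(z)=0$, contradicting
\eqref{e:rot1}.
\end{proof}

\subsection{Tangent vectors and positivity}

Write $\partial_2$ for the vertical unit vector.

\begin{lemma}\label{l:tilt}
Let $f$ be a disk isotopy whose time-one map is the identity near $\partial D$ and
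preserves a finite subset $X$ of the open horizontal diameter. If
$w_f(x;\partial_2)>0$ for all $x\in D$, then $\beta(f,X)$ is positive.
\end{lemma}

\begin{proof}
Extend the map $f$ to $\R^2=\mathbb{C}$ by the identity. The positive function
$a(y)=w_f(f^{-1}(y);\partial_2)$ equals an integer $m$ near $\partial D$, and we
extend it by $m$. For $s\in[0,1]$ consider the unit vector field
\[
V_s=e^{2\pi i s a}\,\partial_2 .
\]
It has no zeros, so by the Poincar\'e--Bendixson theorem it has no bounded
half-orbit. It is constant outside $D$, so an orbit which leaves $D$ follows a
straight ray and does not return. Hence every orbit crosses the line
$e^{2\pi ism}(\R-2i)$ exactly once.

Define a diffeomorphism $\Psi_s=(u_s,v_s)$ of $\R^2$ by letting $\Psi_s^{-1}(u,v)$
be the image of $e^{2\pi ism}(u-2i)$ under the flow of $V_s$ for time $v+2$. Then
$\Psi_0=\operatorname{id}$. Since $V_1$ is a positive multiple of $f_*\partial_2$,
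the map $\Psi_1\circ f$ preserves every oriented vertical line. We may therefore
continue the path $\Psi_s$ linearly from $\Psi_1$ to $f^{-1}$ without changing its
first coordinate.

The resulting path in $\Diff^+(\R^2)$ runs from the identity to $f^{-1}$. Near the
point $-3ie^{2\pi ism}$ the map $\Psi_s$ is the rotation through $-sm$ turns, so
along this path the tangent vectors at $-3i$ wind $-m$ times. The same is true for
the inverse of the given isotopy, extended to the plane. The two paths are
therefore homotopic, and the motion $\Psi_s(X)$ represents $\beta(f,X)^{-1}$.

We read off the crossings of this motion from the first coordinate. We have
$du_s(V_s)=0$ and $du_s(iV_s)<0$. Differentiating the first identity in $s$ gives
\[
V_s(\partial_su_s)=-2\pi a\,du_s(iV_s)>0 .
\]
Thus $\partial_su_s$ is strictly increasing along each orbit of $V_s$. Whenever two
points of $\Psi_s(X)$ lie on a vertical line, the upper one is moving to the right
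relative to the lower one. Every crossing is therefore transverse and clockwise,
and $\beta(f,X)^{-1}$ is a product of the $\sigma_i^{-1}$.
\end{proof}

We will apply Lemma \ref{l:tilt} to all powers of a braid, each time with a bounded
error. The next lemma removes the error. It is a special case of results of Lee
and Lee \cite{LL}, and we include its short proof. Say that $\beta\in B_n$ is
\emph{bounded below} if there is an integer $C$ such that $\Delta^{2C}\beta^k$ is
positive for all $k\ge0$.

\begin{lemma}\label{l:garside}
If a conjugate of a positive power of $\beta$ is bounded below, then $\beta$ is
conjugate to a positive braid.
\end{lemma}

\begin{proof}
Every braid becomes positive after multiplication by a large power of the central
element $\Delta^2$. Hence $\beta$ itself is bounded below, say with constant $C$.

Write $b\preceq b'$ if $b^{-1}b'$ is positive. This is a left-invariant lattice
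order on $B_n$ \cite{Ga,ECH}. Put
\[
c_k=1\wedge\beta\wedge\dots\wedge\beta^k .
\]
Then $\Delta^{-2C}\preceq c_{k+1}\preceq c_k$. The exponent sum drops whenever
$c_{k+1}\ne c_k$, so $c_{k+1}=c_k$ for some $k$. For this $k$ we have
$c_k=1\wedge\beta c_k\preceq\beta c_k$, which says that $c_k^{-1}\beta c_k$ is
positive.
\end{proof}

\section{Braids realized with nonnegative rotation}\label{s:braids}

\subsection{Pseudo-Anosov braids}

Let $b$ be a pure pseudo-Anosov braid on a subset $X$ of the horizontal diameter.
Collapse $\partial D$ to a point $\infty$, and let $\phi$ be the pseudo-Anosov
representative of $b$ on the sphere with marked points $X\cup\{\infty\}$; see
\cite{FLP}. We assume that $\phi$ fixes each of its singular points, which can be
arranged by passing to a power. A point is called \emph{regular} if it is neither
marked nor singular.

In flat polar coordinates about a marked or singular point, $\phi$ has the form
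$(r,\theta)\mapsto(rA(\theta),B(\theta))$, with $A>0$ smooth and $B$ a circle
diffeomorphism. Blowing up all of these points therefore turns $\phi$ into a
diffeomorphism of a compact surface $S$. We identify $S$ with the complement in
$D$ of disjoint round holes, the holes arising from $X$ being centered at the
points of $X$. Extend $\phi$ radially over the holes, and choose an isotopy of
homeomorphisms from the identity to $\phi$ whose braid on $X$ is $b$.

This defines $w_{\phi^k}(x,y)$ for all $k$. We define $w_{\phi^k}(x;v)$ for
$x\in\inte S$ by the limit in (W1), and on $\partial S$ by continuity. It is a
continuous lift of the angle from $v$ to $D\phi^k(x)v$, and it satisfies (W2) and
(W3).

\begin{lemma}\label{l:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item There is a constant $C$ with $w_{\phi^k}(x;v)\ge-C$ for all $k\ge0$, all
$x\in S$ and all $v$.
\item For some $k$, the map $\phi^k$ has distinct regular fixed points $x,y$ with
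$w_{\phi^k}(x,y)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a Markov partition into rectangles $R_i$ whose interiors consist of regular
points. Its transition graph has one edge from $i$ to $j$ for each component of
$\inte R_i\cap\phi^{-1}(\inte R_j)$, and it is strongly connected.

On $\inte R_i$ choose a nonvanishing vector field $e_i$ tangent to the unstable
foliation, and a continuous lift $\theta_i$ of its argument. The function
$\theta_i$ is bounded. Indeed, near a circle of $\partial S$ the rectangle occupies
finitely many sectors of the standard prong model, and in each of them the leaves
make a bounded angle with the radial direction. For $x$ in the component belonging
to an edge $\epsilon$ from $i$ to $j$, we have
\[
w_\phi(x;e_i)=\theta_j(\phi(x))-\theta_i(x)+m_\epsilon
\]
for a constant $m_\epsilon\in\frac12\Z$. Call the sum of the $m_\epsilon$ along a
path its \emph{weight}. For an orbit segment which avoids the boundaries of the
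rectangles, the winding of the unstable direction differs from the weight of its
path by a uniformly bounded amount. For a periodic such orbit the two are equal.

Suppose that every closed path has nonnegative weight. Removing closed subpaths
shows that the weights of all paths are bounded below. This gives the inequality
in (1) for the unstable direction at a dense set of points. The general case
follows from (W2) and continuity.

Suppose now that some closed path has negative weight. Fix a finite path
$\epsilon_{-l}\cdots\epsilon_l$ whose cylinder set has closure in the interior of
one rectangle. Choose distinct closed paths $c,c'$, with the same base vertex and
the same length $p$, which both contain this finite path. By including many
repetitions of the negative closed path, we may assume that $c$ has negative
weight.

The bi-infinite concatenations of $c$ and $c'$ code a compact $\phi^p$-invariant
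set $\Lambda$. Its orbits enter the interior of a rectangle at arbitrarily large
positive and negative times. Hence they never meet the boundary of a rectangle, the
coding of $\Lambda$ is injective, and $\Lambda\subset\inte S$. By (W1) and
compactness, $w_{\phi^p}$ is bounded on pairs of distinct points of $\Lambda$.

Let $x$ be the periodic point coded by $c$, and let $y_N$ be the one coded by
$c^Nc'$. They are distinct, and both are fixed by $\phi^{p(N+1)}$. Since
$\rot_{\phi^p}(x)$ is the weight of $c$, there is an $M$ with
$w_{\phi^{pM}}(x;v)<-1$ for all $v$. By (W1), we have $w_{\phi^{pM}}(x,y)<-1$ for
all $y\ne x$ in some neighborhood of $x$. The points $\phi^{pj}(y_N)$ with
$0\le j\le N$ lie in this neighborhood, apart from a number of exceptions bounded
independently of $N$. Splitting the orbit into blocks of length $pM$, we find that
\[
w_{\phi^{p(N+1)}}(x,y_N)\le-N/M+O(1).
\]
Thus (2) holds.
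\end{proof}

The second alternative passes to every map which realizes the braid. This is an
instance of the persistence of pseudo-Anosov orbits, which goes back to Asimov and
Franks \cite{AF}. We give the argument for the version we need.

\begin{lemma}\label{l:persist}
Let $f$ be a disk isotopy with $\beta(f,X)=b$, and let $x,y$ be distinct regular
fixed points of $\phi^k$. Then $f^k$ has distinct fixed points
$x',y'\in\inte D$ with $w_{f^k}(x',y')=w_{\phi^k}(x,y)$.
\end{lemma}

\begin{proof}
Let $D_X$ be the blow-up of $D$ at $X$. The maps $\phi^k$ and $f^k$ induce isotopic
homeomorphisms $h_0$ and $h_1$ of $D_X$. Here we blow up the pseudo-Anosov map only
at the marked points, which does not affect the braid formed by $X$, $x$ and $y$.
Let $h_s$ be an isotopy from $h_0$ to $h_1$.

We use the standard fact that a lift of $h_0$ to the universal cover which fixes a
regular point has no other fixed point; see \cite{FLP,JG}. In particular $\{x\}$
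and $\{y\}$ are distinct Nielsen classes, each of index $\pm1$. Let $A_s$ and $B_s$
be the corresponding Nielsen classes of $h_s$. They are disjoint.

They also avoid $\partial D_X$. Indeed, a lift of $h_s$ which fixes a boundary point
commutes with the infinite cyclic stabilizer of that boundary component. The
corresponding lift of $h_0$ then commutes with it too, and so cannot have exactly
one fixed point.

Each $h_s$ descends to a homeomorphism of $D$, which has a unique homotopy class of
isotopies from the identity with braid $b^k$ on $X$. The winding number
$w_{h_s}(x',y')$ is then a continuous integer-valued function on the compact set
\[
\{(s,x',y') : x'\in A_s,\ y'\in B_s\}.
\]
The subset on which it equals $w_{\phi^k}(x,y)$ is open and closed in the fixed
point set of the family $h_s\times h_s$. Its fixed point index is therefore
independent of $s$. At $s=0$ the index is $\pm1$, so the subset is nonempty at
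$s=1$.
\end{proof}

\subsection{The characterization of positive braids}

We can now prove Theorem \ref{t:braid}, which we state again in two parts.

\begin{theorem}[Theorem \ref{t:braid}]
\leavevmode
\begin{enumerate}
\item If a disk isotopy $f$ has nonnegative rotation, then $\beta(f,X)$ is
conjugate to a positive braid for every finite invariant set $X\subset\inte D$.
\item Every positive braid arises in this way.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (1) by induction on $n=|X|$, the case $n=1$ being trivial. Powers of $f$
have nonnegative rotation, and by Lemma \ref{l:garside} we may replace $f$ by a
power. So assume that $b=\beta(f,X)$ is pure. By the Nielsen--Thurston
classification, after passing to a further power we are in one of three cases.

Suppose first that $b=\Delta^{2m}$. Any two points of $X$ then have winding number
$m$. Lemma \ref{l:pairs} gives $m\ge0$, so $b$ is positive.

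Suppose next that $b$ preserves the isotopy class of a simple closed curve which
encloses a subset $Y\subset X$ with $2\le|Y|<n$. After conjugation the curve is
round and the points of $Y$ are consecutive. Let $b_1$ be the sub-braid on $Y$, and
let $b_0$ be the sub-braid obtained by deleting all but one point of $Y$. Then $b$
is recovered by replacing that strand of $b_0$ by $|Y|$ strands parallel in the
diagram, and inserting $b_1$ into this cable. Both $b_0$ and $b_1$ are braids of
smaller $f$-invariant sets, so by induction they are conjugate to positive braids
$p_0$ and $p_1$. Cable the first conjugating braid and insert the second one into
the cable. The result conjugates $b$ to the cable of $p_0$ with $p_1$ inserted,
which is positive.

Suppose finally that $b$ is pseudo-Anosov, with all singular points fixed. By
Lemmas \ref{l:pairs} and \ref{l:persist}, the second alternative of Lemma
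\ref{l:dichotomy} is impossible. So the first one holds, and we take $C$ to be an
integer. Apply Lemma \ref{l:collar} to $\phi^k$, and extend the resulting map over
the holes by the identity. We get a disk isotopy with braid $b^k$, whose time-one
map is the identity near $\partial D$, and under which all tangent vectors have
winding number greater than $-C-1$. After adding $C+1$ full rotations, Lemma
\ref{l:tilt} shows that $\Delta^{2C+2}b^k$ is positive. Since $C$ does not depend
on $k$, the braid $b$ is bounded below, and Lemma \ref{l:garside} completes the
induction.

For (2) we use the usual description of positive braids by second order equations;
compare \cite{GVV}. Represent the closed braid by smooth graphs $x_i(t)$ which
cross transversally, and put $y_i=-\dot x_i$. The curves $(x_i(t),y_i(t))$ are
disjoint and realize the braid. Choose a smooth function $E(t,x,y)$, periodic in
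$t$ and equal to $x$ outside a compact set, such that they solve
\[
\dot x=-y,\qquad\dot y=E(t,x,y).
\]
The flow preserves a large disk. Under the linearized flow a vertical vector always
turns counterclockwise, so no vector can pass the vertical direction clockwise.
Hence all rotation numbers are nonnegative.
\end{proof}

\section{Reeb flows}\label{s:reeb}

Throughout this section $\lambda$ is a dynamically convex contact form on $S^3$.

\subsection{Braids about a Hopf orbit}

\begin{theorem}[Theorem \ref{t:closure}]\label{t:closure2}
Let $P$ be a Hopf orbit, and let $L$ be a finite union of other periodic orbits.
The braid formed by $L$ about $P$ is conjugate to $\Delta^{-2}p$ with $p$ positive.
If $L$ is a knot of genus $g$ and $n=\lk(L,P)$, then $p$ has length $n^2+2g-1$.
\end{theorem}

\begin{proof}
Since $P$ is unknotted, the fibers of $\Pi:M_P\to\R/\Z$ are disks. Identify $M_P$
with $D\times\R/\Z$ so that $\Pi$ is the projection, $\partial D$ is oriented as
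$P$, and the circles $\{x\}\times\R/\Z$ with $x\in\partial D$ are homotopic in
$\partial M_P$ to meridians of $P$. Following the flow once around $\R/\Z$ defines
a disk isotopy $\psi$. The braid in question is $\beta(\psi,X)$, where $X$ is the
intersection of $L$ with a fiber.

On the interior of $M_P$, the normal bundle of the flow is identified both with
$\xi$ and with $TD$. It thus carries two frames, $\tau$ and the product frame. A
vector field normal to $\partial M_P$ gives a nonvanishing section of this bundle
near the boundary. Along a meridian of $P$, this section makes one turn relative to
$\tau$ and no turn relative to the product frame. The meridian generates
$H_1(M_P)$. Hence along any loop $\gamma$ the product frame makes $\lk(\gamma,P)$
turns relative to $\tau$.

Let $x\in\inte D$ be fixed by $\psi^k$, and let $\gamma$ be the corresponding
periodic orbit. The comparison of frames gives
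\begin{equation}\label{e:frames}
\rot_{\psi^k}(x)=\rho(\gamma)-k>-k .
\end{equation}
A fixed point $x\in\partial D$ of $\psi^k$ corresponds to a closed orbit in
$\partial M_P$. This orbit runs along $P$ a positive number of times, and that
number is $\rot_{\psi^k}(x)$. It follows that $\psi$ followed by one full rotation
has nonnegative rotation. By Theorem \ref{t:braid}, $\Delta^2\beta(\psi,X)$ is
conjugate to a positive braid $p$.

If $L$ is a knot, the exponent sum of $\beta(\psi,X)$ is the linking number of $L$
with its push-off along the product frame. This is $\slk(L)+n=2g-1+n$. Adding the
length $n(n-1)$ of $\Delta^2$ gives the length of $p$.
\end{proof}

\subsection{A contact form on the exterior of an orbit}

Fix a simple orbit $K$ of genus $g\ge1$. The \emph{degree} of a loop in
$S^3\setminus K$ is its linking number with $K$. By \eqref{e:sl} and dynamical
convexity, the rotation number of $K$ in the Seifert framing satisfies
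\begin{equation}\label{e:fast}
r:=\slk(K)+\rho(K)>2g .
\end{equation}
This inequality will allow us to change the form near $K$ without creating orbits
of degree at most $2g$, other than meridians on the boundary.

Let $N$ be the complement of an open tubular neighborhood of $K$. Call a contact
form $\alpha$ for $\xi|_N$ \emph{adapted} if it has the following two properties.
\begin{itemize}
\item Its Reeb field is positively transverse to the fibers of a fibration
$N\to\R/\Z$ in the class $\lk(\cdot,K)$.
\item The boundary $\partial N$ is a negative Morse--Bott torus foliated by
meridians of $K$.
\end{itemize}
Here \emph{negative} means, as in \cite{CGH1}, that the linearized return map is a
shear which turns the vectors transverse to the torus clockwise.

\begin{lemma}\label{l:adapted}
There is an adapted form $\alpha$ such that every periodic orbit of $\alpha$ in
$\inte N$ of degree at most $2g$ has a neighborhood on which $\alpha=\lambda$.
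\end{lemma}

\begin{proof}
By Martinet's normal form, $K$ has a tubular neighborhood $U$ with coordinates
$t,\theta\in\R/\Z$ and $s\ge0$ in which
\[
\lambda=Te^{F}(dt+s\,d\theta).
\]
Here $T$ is the period of $K=\{s=0\}$, the coordinate $s$ is a constant multiple of
the squared radius, and $F$ is smooth on $U$ and vanishes to second order along
$K$. We choose the coordinates so that the curves $\theta=\text{const}$ give the
Seifert framing. The Reeb field is a positive multiple of
\begin{equation}\label{e:reeb}
(1+sF_s)\,\partial_t-F_s\,\partial_\theta+(F_\theta-sF_t)\,\partial_s .
\end{equation}
The functions $F$, $F_t$ and $F_\theta$ are $O(s)$, and
$-F_s=\Omega(t,\theta)+O(\sqrt s)$. The equation
\begin{equation}\label{e:lin}
d\theta/dt=\Omega(t,\theta)
\end{equation}
describes the linearized flow on rays, and has rotation number $r$.

We first define the form. Let $C_0$ be a bound for $|F|/s$ and $|F_s|$, and fix
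$M>5C_0$. For small $\delta>0$ let $N=S^3\setminus\{s<\delta/8\}$. Choose a cutoff
function $\chi(s)$ which is $0$ for $s\le\delta/4$ and $1$ for $s\ge\delta/2$, with
$0\le s\chi'\le4$. Choose $G(s)$ such that
\begin{itemize}
\item $G=0$ for $s\ge\delta$, and $-M\le G'\le0$ on $[\delta/2,\delta]$;
\item $G'=-M$ on $[\delta/4,\delta/2]$, and $G'\le-M$ on $[\delta/8,\delta/4]$;
\item $1+sG'$ has a simple zero at $s=\delta/8$ and is positive for $s>\delta/8$.
\end{itemize}
Define $\alpha$ by replacing $F$ with $\widetilde F=\chi F+G$. Then
$\widetilde F_s\le F_s$, and for small $\delta$ we have $1+s\widetilde F_s>0$ in
$U\cap\inte N$. So $t$ can be used as time there, and \eqref{e:reeb} gives
\begin{equation}\label{e:estimates}
\frac{d\theta}{dt}=\frac{-\widetilde F_s}{1+s\widetilde F_s}
\ge-\widetilde F_s\ge\Omega-C\sqrt s,
\qquad\Bigl|\frac{ds}{dt}\Bigr|\le Cs,
\end{equation}
with $C$ independent of $\delta$. For the second estimate, note that $s$ is
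constant along orbits where $s\le\delta/4$, while $1+s\widetilde F_s\ge\frac12$ in
the rest of a sufficiently small $U$. Both estimates hold for $\lambda$ as well.

On $\partial N$ the Reeb field of $\alpha$ is a positive multiple of
$\partial_\theta$. The linearized return map sends $\partial_s$ to
$\partial_s+c_1\partial_t$ modulo $\partial_\theta$, with $c_1>0$. The vectors
$\partial_s$ and $Y=\partial_\theta-s\partial_t$ form a positive basis of $\xi$,
and $\partial_t=-Y/s$ modulo $\partial_\theta$. Hence $\partial N$ is a negative
Morse--Bott torus.

We next find the fibration. Let $\bar\theta(t,\theta)$ be the average over
$[t,t+l]$ of the real-valued solution of \eqref{e:lin} through $(t,\theta)$. Then
$\bar\theta-\theta$ is a function on the torus, and $\partial_\theta\bar\theta>0$.
Since $r>0$, for large $l$ the function $\bar\theta$ has positive derivative along
\eqref{e:lin}. After shrinking $U$, the first estimate in \eqref{e:estimates} gives
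\[
d\bar\theta/dt\ge c>0
\]
along the orbits of both $\lambda$ and $\alpha$ in $U\cap\inte N$, with $c$
independent of $\delta$.

On $U\setminus K$ we have $d\Pi-d\bar\theta=d\Phi$ for a bounded function $\Phi$.
Let $\kappa$ be a function of $\log s$ which increases from $0$ near $K$ to $1$
near $\partial U$. Put $\eta=d\bar\theta+d(\kappa\Phi)$ on $U\setminus K$, and
$\eta=d\Pi$ elsewhere. If the derivative of $\kappa$ is small enough, the second
estimate in \eqref{e:estimates} gives $\eta(R)>0$. The closed form $\eta$ does not
depend on $\delta$, and it equals $d\bar\theta$ on a smaller tube $U'$. Once
$\{s\le\delta\}\subset U'$, it is also positive on the Reeb field of $\alpha$, and
it defines the required fibration. Thus $\alpha$ is adapted.

Finally, suppose that a periodic orbit of $\alpha$ in $\inte N$ has degree at most
$2g$ and meets $\{s\le\delta\}$. Its degree is the integral of $\eta$, so $t$
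increases by at most $2g/c$ while it stays in $U'$. During this time
$s\le\delta e^{2gC/c}$. For small $\delta$ the orbit therefore never leaves $U'$.
It closes up after $t$ has increased by an integer $j$ with $1\le j\le2g/c$, and
$\theta$ has then increased by at most $2g$.

By \eqref{e:estimates} and Gronwall's inequality, some solution of \eqref{e:lin}
increases by at most $2g+O(\sqrt\delta)$ in time $j$. On the other hand, the
time-$j$ maps of \eqref{e:lin} have rotation number $jr>2g$, by \eqref{e:fast}.
Since $2g$ is an integer, every solution increases by more than $2g$ in time $j$,
and by compactness the excess is bounded below. For small $\delta$ this is a
contradiction.
\end{proof}

\subsection{Finding a Hopf orbit}

Let $\alpha$ be an adapted form whose periodic orbits in $\inte N$ are
nondegenerate. Colin, Ghiggini and Honda associate to it chain complexes $C_j$ over
$\F_2$. The torus $\partial N$ contributes two meridians $e$ and $h$. In the
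framing given by the torus, $h$ is assigned the index $0$ and every iterate of $e$
the index $-1$. The complex $C_j$ is generated by the monomials
\[
e^{l}\,h^{\varepsilon}\prod_i a_i^{m_i}
\]
of total degree $j$. Here $\varepsilon\in\{0,1\}$, the $a_i$ are distinct simple
orbits in $\inte N$, and $m_i=1$ if $a_i$ is hyperbolic. The differential lowers
the ECH index by one. The coefficient of $e^j$ in $\partial(he^{j-1})$ is zero,
because the two gradient lines from $h$ to $e$ cancel.

\begin{theorem}[Colin--Ghiggini--Honda]\label{t:CGH}
Multiplication by $e$ is a chain map $C_{j-1}\to C_j$, and the following hold.
\begin{enumerate}
\item The direct limit of the groups $H(C_j)$ is
$\widehat{ECH}(S^3)\cong\F_2$.
\item The group $H(C_j/eC_{j-1})$ is the degree $j$ part of the sutured embedded
contact homology of the exterior of $K$. It vanishes for $j>2g$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 1.1.1]{CGH1}, and the identification in (2) is in
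\cite[Section 10]{CGH1}. By \cite{CGH2} the sutured group is isomorphic to knot
Floer homology, with the degree corresponding to the Alexander grading up to a
shift and a sign. It is nonzero in degree $0$, and the Alexander gradings lie in an
interval of length $2g$ \cite{OS}. This gives the vanishing. The long exact
sequences of the pairs $(C_j,eC_{j-1})$ now show that
\begin{equation}\label{e:rank}
H(C_{2g})\cong\F_2 .
\end{equation}

Since $N\subset S^3$, the ECH index of a curve is the difference of the absolute
gradings of its ends. The absolute grading is given by the formula \cite{Hu}
\begin{equation}\label{e:index}
I\Bigl(\prod_ia_i^{m_i}\Bigr)=\sum_im_i^2\slk(a_i)+\sum_{i\ne i'}m_im_{i'}\lk(a_i,a_{i'})
+\sum_i\sum_{l=1}^{m_i}\CZ(a_i^l),
\end{equation}
in which $e$ and $h$ are allowed among the $a_i$ and all indices are computed in
the frame $\tau$. Along a meridian the torus framing makes one turn relative to
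$\tau$. Hence
\[
\slk(e)=\slk(h)=-1,\qquad\CZ(e^l)=2l-1,\qquad\CZ(h)=2 .
\]
The two meridians link neither each other nor any orbit in $\inte N$. So for a
monomial $a$ in the interior orbits,
\begin{equation}\label{e:index-eh}
I(e^lh^\varepsilon a)=\varepsilon+I(a).
\end{equation}

\begin{theorem}[Theorem \ref{t:axis}]
There is a Hopf orbit $P$ of $\lambda$ with $\lk(P,K)\le2g$.
\end{theorem}

\begin{proof}
Let $\alpha$ be given by Lemma \ref{l:adapted}. Choose adapted forms
$\alpha_k\to\alpha$ in $C^\infty$ which agree with $\alpha$ to infinite order along
$\partial N$ and are nondegenerate in $\inte N$.

We claim that for each $k$ there is a nonempty monomial $a$ in the interior orbits
of $\alpha_k$ with degree at most $2g$ and $I(a)\le2$. If not, then by
\eqref{e:index-eh} the only generators of $C_{2g}$ with $I\le2$ are $e^{2g}$ and
$he^{2g-1}$, in gradings $0$ and $1$. Both are then cycles and neither is a
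boundary. This contradicts \eqref{e:rank}.

Orbits of bounded degree have bounded period. After passing to a subsequence, we
may therefore write these monomials as $a=\prod_ia_i^{m_i}$, where the number of
factors and the $m_i$ do not depend on $k$, and each $a_i$ converges to a periodic
orbit of $\alpha$ of degree at most $2g$. The limit does not lie in $\partial N$.
Indeed, on a collar of $\partial N$ independent of $k$, the coordinate $t$ is
strictly increasing along interior orbits, at a rate which tends to zero at
$\partial N$. By Lemma \ref{l:adapted}, $a_i$ thus converges to the $d_i$-fold
cover of a simple orbit $\gamma_i$ of $\lambda$, for some $d_i\ge1$.

We estimate the terms of \eqref{e:index} for large $k$. Consider two distinct
closed trajectories which converge to the $l$-fold cover of a simple orbit
$\gamma$. The direction of their difference subconverges to a closed orbit of the
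linearized flow on rays. So for large $k$ they wind around each other exactly
$l\rho(\gamma)$ times in the frame $\tau$. If $i\neq i'$ and $\gamma_i=\gamma_{i'}$,
this gives
\[
\lk(a_i,a_{i'})=d_id_{i'}\bigl(\slk(\gamma_i)+\rho(\gamma_i)\bigr)>0 .
\]
If $\gamma_i\ne\gamma_{i'}$, then $\lk(a_i,a_{i'})>0$ by Theorem \ref{t:HS}.
Applying the same observation to the pairs of strands of $a_i$, we get
\[
\slk(a_i)=d_i^2\slk(\gamma_i)+d_i(d_i-1)\rho(\gamma_i)\ge2d_i^2g(\gamma_i)-d_i .
\]
Finally, $\rho(a_i)$ tends to $d_i\rho(\gamma_i)>d_i$, so that
$\CZ(a_i^l)\ge2ld_i+1$. Substituting these bounds in \eqref{e:index} yields
\[
2\ge I(a)\ge\sum_i\bigl(2m_i^2d_i^2\,g(\gamma_i)+(d_i+1)m_i\bigr).
\]
Hence there is only one factor, and it has $m_1=d_1=1$ and $g(\gamma_1)=0$. The
orbit $P=\gamma_1$ is unknotted, and $\slk(P)=-1$ by \eqref{e:sl}. Its degree is at
most $2g$.
\end{proof}

\subsection{Finiteness}

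\begin{proof}[Proof of Theorem \ref{t:main}]
Let $P$ be given by Theorem \ref{t:axis}. It is different from $K$, since $K$ is
knotted. Theorem \ref{t:closure2} presents $K$ as the closure of
$\Delta^{-2}p\in B_n$, where $n=\lk(P,K)\le2g$ and $p$ is positive of length
$n^2+2g-1$. For fixed $g$ there are finitely many such words.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:invariants}]
The bound on the braid index is immediate. The diagram of $\Delta^{-2}p$ has
$2n^2-n+2g-1\le8g^2-1$ crossings.

The front of the positive braid $p$ defines a Legendrian knot in the $1$-jet space
of the circle. Its satellite along the Legendrian unknot with Thurston--Bennequin
number $-1$ has the knot type of the closure of $\Delta^{-2}p$. This is the
$(-1)$-closure of $p$ in the terminology of \cite{CN}. Its Thurston--Bennequin
number is the length of $p$ minus $n^2$, that is, $2g-1$. By Bennequin's inequality
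this value is maximal.
\end{proof}

\appendix

\section{Straightening near the boundary}\label{a:collar}

The following lemma was used for pseudo-Anosov braids. The point is that the loss
of winding does not depend on the diffeomorphism.

\begin{lemma}\label{l:collar}
Let $S\subset\R^2$ be a compact connected surface bounded by round circles, and let
$h$ be an orientation-preserving diffeomorphism of $S$ which preserves each of
them. Let $w(x;v)$ be a continuous lift of the angle from $v$ to $Dh(x)v$, and
assume that $w\ge-C$. Then an isotopy supported in thin collars of $\partial S$
takes $h$ to a diffeomorphism which is the identity near $\partial S$ and for which
the continued lift is everywhere greater than $-C-1$.
\end{lemma}

\begin{proof}
Near a boundary circle use its polar angle $\theta$ and the distance $u\ge0$ from
it. Write $h=(U,\Theta)$, where
\[
U=uA(\theta)+O(u^2),\qquad\Theta=B(\theta)+O(u),\qquad A>0,\quad B'>0 .
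\]
Lift $B$ to $\R$ so that $B(\theta)-\theta$ is the value of $w$ on the vector
tangent to the circle. Then $B(\theta)-\theta\ge-C$.

Let $\kappa(u)\in[0,1]$ vanish near $u=0$, equal $1$ for $u\ge\epsilon$, and
satisfy $|u\kappa'|\le\epsilon$. Replace $h$ by
\[
\bigl(\kappa U+(1-\kappa)u,\ \kappa\Theta+(1-\kappa)B\bigr).
\]
The Jacobian matrix of this map is
\[
\begin{pmatrix}
\kappa A+1-\kappa+O(\epsilon)&O(\epsilon)\\
O(1)&B'+O(\epsilon)
\end{pmatrix}.
\]
For small $\epsilon$ the map is thus a local diffeomorphism which preserves the
boundary and has degree one, and hence it is a diffeomorphism. The same holds along
the linear interpolation from $1$ to $\kappa$. The image of $\partial_\theta$ makes
an angle $O(\epsilon)$ with $\partial_\theta$. So in the collar the winding of
$\partial_\theta$ is $B(\theta)-\theta+O(\epsilon)>-C-\frac12$.

On a smaller collar the new map is $(u,B(\theta))$. There we interpolate linearly,
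with a coefficient depending on $u$, from $B(\theta)$ to $\theta+m$, where
$m\ge-C$ is an integer. The resulting map preserves the circles $u=\text{const}$ in
this collar and is the identity near the boundary. The winding of $\partial_\theta$
there is at least $-C$. By (W2), all vectors in the collars have winding greater
than $-C-1$.
\end{proof}

\section{The full twist is needed}\label{a:example}

We show that $\Delta^{-2}$ cannot be replaced by $\Delta^{-1}$ in Theorem
\ref{t:closure}. The construction inserts a negative twist into a periodic flow, in
the spirit of the examples of Abbondandolo, Bramham, Hryniewicz and Salom\~ao
\cite{ABHS}.

Fix $k\ge5$, and take the ellipsoid whose two axis orbits have periods $k$ and
$k+1$. Its Reeb flow is periodic. The regular orbits have $\rho=2k+1$, and they
link one of the axes, a Hopf orbit $P$, exactly $k$ times. Near a regular orbit the
contact form can be written as $T\,dt+s\,d\theta$. Replace it by
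\[
(T+H(s))\,dt+s\,d\theta,
\]
where $H$ vanishes outside a small neighborhood of $s=0$ and $0\le H'\le2k-1$, with
the upper bound attained on some torus. The new Reeb field is proportional to
$\partial_t-H'\partial_\theta$. A closed orbit which runs $l$ times along the tube
has
\[
\rho=l(2k+1-H')\ge2,
\]
so the new form is dynamically convex.

Let $L$ consist of two orbits on a torus where $H'=2k-1$, and let $\beta$ be its
braid about $P$. Take one point of each orbit in the same component of the
intersection of the tube with a page. By the comparison of frames used in
\eqref{e:frames}, these points wind around each other
\[
(2k+1)-(2k-1)-k=2-k
\]
times in $k$ returns. If $\beta$ were conjugate to $\Delta^{-1}p$ with $p$ positive,
then the pure braid $\Delta^{2k}\beta^{2k}$ would be conjugate to a positive braid,
because conjugation by $\Delta$ preserves positivity. But in this braid the two
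points have winding number $k+2(2-k)=4-k<0$.

\end{document}
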